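\documentclass[reqno,oneside,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\QH}{QH}
\DeclareMathOperator{\BQH}{BQH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\IG}{IG}
\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\rk}{rk}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gt}{\mathfrak{t}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\rA}{\mathrm{A}}
\newcommand{\rB}{\mathrm{B}}
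\newcommand{\rC}{\mathrm{C}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rF}{\mathrm{F}}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\rT}{\mathrm{T}}
\newcommand{\rW}{\mathrm{W}}

\begin{document}

\title[Shift operators and coadjoint varieties]{Shift operators and the big quantum cohomology of coadjoint varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Perrin and Smirnov that the big quantum
cohomology of a coadjoint variety is regular and generically semisimple. The proof
applies to every $\rG/\rP$, evaluates no Gromov--Witten invariant and does not use
mirror symmetry. It rests on the observation that equivariant parameters deform the
big quantum cohomology ring trivially. We also recover, without a computer, the
presentations of the quantum cohomology of coadjoint varieties and their relation
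to ADE-singularities.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

According to a conjecture of Dubrovin, the derived category of a Fano variety $X$
should have a full exceptional collection exactly when the \textsf{big quantum
cohomology} $\BQH(X)$ is generically semisimple. For many homogeneous spaces
$\rG/\rP$ the \textsf{small quantum cohomology} $\QH(X)$ is already semisimple. This
fails for most coadjoint varieties \cite{ChPe}. Perrin and Smirnov \cite{PS} described
the failure in terms of ADE-singularities, and proved that $\BQH(X)$ is nevertheless
a regular ring, hence generically semisimple.

Two proofs of their theorem are available.
\begin{description}
\item[Schubert calculus] The original proof \cite{PS} goes type by type. It starts
from explicit presentations of $\QH(X)$ and deforms them by evaluating four-point
invariants on the variety of lines, with a computer in the exceptional types. The idea
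of passing through regularity comes from \cite{CMPS}. The varieties $\IG(2,2n)$ and
$\rF_4/\rP_4$ had been treated earlier, see \cite{GMS,Pe,CMPS}.

\item[Mirror symmetry] Li, Liu, Yu and Zhang \cite{LLYZ} recently proved regularity
for all $\rG/\rP$, as conjectured in \cite{PS}. They identify $\BQH(\rG/\rP)$ with the
Jacobian ring of an unfolding of Rietsch's superpotential. This requires Chow's mirror
theorem for flag varieties \cite{Chow} and its extension to the big quantum
$D$-module \cite{HLYZZ}.
\end{description}
Here we give a third proof, which needs neither a presentation nor a mirror. Apart
from the axioms of quantum cohomology and Borel's description of
$H^*_\rG(\rG/\rP)$, it uses three formal properties of shift operators
(Theorem~\ref{theorem:shift}). These hold for any torus action on any smooth
projective variety, semisimple or not.

\subsection{Statements of results}

Let $K$ be an algebraic closure of the fraction field of the Novikov ring. For a Fano
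variety of Picard rank one this is $\overline{\bQ((q))}$. The first statement is
\cite[Corollary~1.6]{PS} for coadjoint varieties, and is due to \cite{LLYZ} in general.

\begin{theorem}\label{theorem:main}
Let $\rP$ be a parabolic subgroup of a semisimple group $\rG$. Then $\BQH(\rG/\rP)$
is a regular ring, and it is generically semisimple.
\end{theorem}

The $\rG$-equivariant version of this ring is regular for an elementary reason:
$H^*_\rG(\rG/\rP)$ is a polynomial ring. The next result allows us to remove the
equivariant parameters.

\begin{theorem}\label{theorem:trivial}
Let a torus $\rT$, with equivariant parameters $\lambda_1,\dots,\lambda_n$, act on a
smooth projective variety $X$ without odd cohomology. Then there is an isomorphism of
$K[[\lambda_1,\dots,\lambda_n]]$-algebras
\[
  \BQH_\rT(X)\simeq \BQH(X)[[\lambda_1,\dots,\lambda_n]].
\]
\end{theorem}

For semisimplicity alone, homogeneity is not needed.

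\begin{corollary}\label{corollary:fixed-points}
If a torus acts on a smooth projective variety $X$ with finitely many fixed points,
then $\BQH(X)$ is generically semisimple.
\end{corollary}

These three statements are proved in Section~\ref{section:regularity}. We are not aware
of an earlier appearance of the last two. The corollary applies, for instance, to general
hyperplane sections of (co)adjoint varieties, which are stable under a maximal torus
\cite{BP}. The hyperplane section of $\IG(2,6)$ was treated in \cite{BBP}.

\medskip

We now turn to the finer results of \cite{PS}. The \textsf{coadjoint variety} of a
simple group $\rG$ is the closed orbit in $\bP(V_\theta)$, where $V_\theta$ is
irreducible and its highest weight $\theta$ is the highest short root. Outside type
$\rA$ it has Picard rank one. We write $h$ for its hyperplane class and $r$ for its
index. All degrees are half the topological ones, and $\deg q=r$.

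\begin{table}[ht]
\centering
\begin{tabular}{cccccc}
\hline
Type & $X$ & $r$ & $k$ & $d_1,\dots,d_k$ & Short simple roots\\
\hline
$\rB_n$, $n\ge2$ & $\mathrm{Q}_{2n-1}$ & $2n-1$ & $0$ & & $\rA_1$\\
$\rC_n$, $n\ge3$ & $\IG(2,2n)$ & $2n-1$ & $1$ & $2$ & $\rA_{n-1}$\\
$\rD_n$, $n\ge4$ & $\OG(2,2n)$ & $2n-3$ & $2$ & $2,\ n-2$ & $\rD_n$\\
$\rE_6$ & $\rE_6/\rP_2$ & $11$ & $2$ & $3,\ 4$ & $\rE_6$\\
$\rE_7$ & $\rE_7/\rP_1$ & $17$ & $2$ & $4,\ 6$ & $\rE_7$\\
$\rE_8$ & $\rE_8/\rP_8$ & $29$ & $2$ & $6,\ 10$ & $\rE_8$\\
$\rF_4$ & $\rF_4/\rP_4$ & $11$ & $1$ & $4$ & $\rA_2$\\
$\rG_2$ & $\mathrm{Q}_5$ & $5$ & $0$ & & $\rA_1$\\
\hline
\end{tabular}
\smallskip
\caption{Coadjoint varieties of Picard rank one}
\label{table:coadjoint}
\end{table}

\begin{theorem}[{\cite[Theorems 1.3--1.5]{PS}}]\label{theorem:coadjoint}
Let $X$ be as in Table~\ref{table:coadjoint}. There are Schubert classes
$\delta=(\delta_1,\dots,\delta_k)$ with $\deg\delta_i=d_i$, and homogeneous polynomials
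$E_1,\dots,E_k,E\in\bQ[h,\delta]$ with $\deg E_i=r+1-d_i$ and $\deg E=r+1$, such that
the following holds.
\begin{enumerate}
\item We have $\QH(X)=K[h,\delta]/(E_1,\dots,E_k,\,E+qh)$.

\item The scheme $\Spec\QH(X)$ is reduced away from the \textsf{origin} $h=\delta=0$.
Its local ring at the origin is the Jacobian ring of the simple singularity whose type
is in the last column of Table~\ref{table:coadjoint}. In particular, $\QH(X)$ is
semisimple exactly in types $\rB_n$ and $\rG_2$.

\item The deformation of $\QH(X)$ in the directions $\delta$ is
\[
  \BQH_\delta(X)=K[h,\delta][[t_{\delta_1},\dots,t_{\delta_k}]]\big/
  \big(\widetilde E_1,\dots,\widetilde E_k,\widetilde E\big),
\]
where, for $\gt=(t_{\delta_1},\dots,t_{\delta_k})$ and $\gm=(h,\delta)+\gt$, we have
\[
  \widetilde E_i\equiv E_i+qt_{\delta_i},\qquad
  \widetilde E\equiv E+qh \pmod{\gt\gm}.
\]
\end{enumerate}
\end{theorem}

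In \cite{PS} the terms $qh$ and $qt_{\delta_i}$ carry non-zero integer coefficients,
which we have scaled to $1$. There, Theorem~\ref{theorem:coadjoint} is used to prove
regularity. We argue in the opposite direction: regularity forces the terms
$qt_{\delta_i}$ to occur, and this determines the degrees of the generators and relations.

\subsection{Structure of the paper}

Section~\ref{section:preliminaries} fixes notation and states the results that we quote.
In Section~\ref{section:regularity} we turn shift operators into derivations and prove
Theorems~\ref{theorem:main} and~\ref{theorem:trivial}. The method is an algebraic form
of the idea that the spectrum of quantum cohomology is Lagrangian \cite{GK,HMT}, with
Seidel elements as coordinates conjugate to the equivariant parameters \cite{Te}.
Section~\ref{section:coadjoint} proves Theorem~\ref{theorem:coadjoint}. It solves the
quantum relations on the Cartan subalgebra, as was done for minuscule spaces in
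\cite{CMP}, using eigenvectors of Coxeter elements as in \cite{Ko}.

\section{Preliminaries}\label{section:preliminaries}

Varieties are complex, and cohomology has rational coefficients.

\subsection{Conventions for quantum cohomology}

Let $X$ be smooth and projective, without odd cohomology. Its Novikov ring consists of
the series $\sum c_dq^d$ with $c_d\in\bQ$, where $d$ runs over effective curve classes
modulo torsion. Choose a homogeneous basis $\Delta_0=1,\Delta_1,\dots,\Delta_s$ of
$H^*(X)$, with dual coordinates $t=(t_0,\dots,t_s)$. Put $\tau=\sum t_a\Delta_a$ and
$\partial_a=\partial/\partial t_a$. Then $\BQH(X)$ is the module
$H^*(X)\otimes K[[t]]$ with the product defined by
\begin{equation}\label{eq:product}
  \int_X(\Delta_a\star\Delta_b)\cup\Delta_c=\sum_{d,m}\frac{q^d}{m!}
  \langle\Delta_a,\Delta_b,\Delta_c,\tau,\dots,\tau\rangle_{0,m+3,d}.
\end{equation}
The product does not depend on $t_0$. Setting $t=0$ gives $\QH(X)$, with product
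$\star_0$. If $\delta$ is a subset of the basis, then $\BQH_\delta(X)$ is obtained by
setting to zero the coordinates dual to the other basis elements.

We call $\BQH(X)$ \textsf{generically semisimple} if its base change to the fraction
field of $K[[t]]$ is a product of fields. This base change is a finite-dimensional
algebra and a localisation of $\BQH(X)$. So it suffices that $\BQH(X)$ be reduced, and in
particular it suffices that it be regular.

\subsection{Shift operators}

Let a torus $\rT$ act on $X$. Write
$S=H^*_\rT(\pt)=\bQ[\lambda_1,\dots,\lambda_n]$, where the $\lambda_i$ form a basis of
the character lattice. Lift the $\Delta_a$, in any way, to a homogeneous $S$-basis of
$H^*_\rT(X)$. With equivariant invariants, \eqref{eq:product} defines a product whose
structure constants are series in $q$ and $t$ with coefficients in $S$. We set
\[
  \BQH_\rT(X)=\bigoplus_a K[[\lambda,t]]\,\Delta_a,
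  \qquad\text{so that}\qquad \BQH_\rT(X)/(\lambda)=\BQH(X).
\]
The \textsf{quantum connection} consists of the operators
\[
  \nabla_a=z\partial_a+\Delta_a\star{}\qquad\text{on}\qquad M=\BQH_\rT(X)[[z]].
\]
It is flat, that is, $[\nabla_a,\nabla_b]=0$.

A cocharacter $\xi$ of $\rT$ defines a bundle over $\bP^1$ with fibre $X$. Counting its
sections gives the \textsf{shift operator} $\bS_\xi$. It was introduced in
\cite{OP,BMO,MO} and refines a construction of Seidel \cite{Se}. We use Iritani's
version for big quantum cohomology.

\begin{theorem}[{\cite[Section 3]{Ir}}]\label{theorem:shift}
The additive maps $\bS_\xi\colon M\to M$ have the following properties.
\begin{enumerate}
\item $\bS_\xi\circ f(\lambda,t,z)=f(\lambda-z\xi,t,z)\circ\bS_\xi$ for all
$f\in K[[\lambda,t,z]]$.
\item $\bS_\xi$ commutes with every $\nabla_a$.
\item $\bS_\xi\circ\bS_{-\xi}$ is multiplication by a Novikov monomial.
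\end{enumerate}
\end{theorem}

More precisely, by \cite[Definition 3.9, Remarks 3.10 and 3.11]{Ir} each
$\bS_\xi(\Delta_a)$ is a series in $q$ and in the scalar variables $t$, with coefficients
in $H^*_\rT(X)[z]$. Rule (1) extends $\bS_\xi$ to $M$. Properties (2) and (3) can be
checked on the basis, where they are \cite[Corollaries 3.15 and 3.16]{Ir}. Both come from
a single localisation formula \cite[Theorem 3.14]{Ir}, which also gives
$\bS_0=\mathrm{id}$.

\subsection{Borel's presentation}\label{subsection:borel}

Let $X=\rG/\rP$, let $\rT\subset\rP$ be a maximal torus, and let $\rW_\rP\subset\rW$ be
the Weyl groups. By Chevalley's theorem there are homogeneous, algebraically independent
generators
\[
  H^*_\rG(\pt)=S^\rW=\bQ[u_1,\dots,u_n],\qquad
  H^*_\rG(X)\simeq S^{\rW_\rP}=\bQ[x_1,\dots,x_n].
\]
The Jacobian $\nu=\det(\partial u_i/\partial\lambda_j)$ is a non-zero multiple of the
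product of the positive roots \cite[Chapter 3]{Hu}. The $S^\rW$-module $H^*_\rG(X)$ is
free, and (see \cite{Br})
\[
  H^*_\rT(X)=H^*_\rG(X)\otimes_{S^\rW}S,\qquad
  H^*(X)=\bQ[x_1,\dots,x_n]/(u_1,\dots,u_n).
\]

\section{Regularity and semisimplicity}\label{section:regularity}

In this section we write $A=\BQH(X)$ and $A_\rT=\BQH_\rT(X)=M/zM$. We identify an element
of $A_\rT$ with the operator of multiplication by it.

\subsection{Derivations}

\begin{lemma}\label{lemma:derivation}
Let $\Psi$ be a $K[z]$-linear endomorphism of $M$ that commutes with every $\nabla_a$.
Assume that there are elements $\sigma=\sum_a\sigma^a\Delta_a$ and $\beta(f)$ of $A_\rT$
such that
\[
  \Psi\equiv\sigma \pmod z,\qquad [\Psi,f]\equiv z\beta(f)\pmod{z^2}
  \quad\text{for all } f\in K[[\lambda,t]].
\]
Then $A_\rT$ has a $K$-derivation $D$ with
$D(f)=\beta(f)-\sum_a\sigma^a\partial_af$ for all $f\in K[[\lambda,t]]$.
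\end{lemma}

\begin{proof}
The operator $\Psi-\sum_a\sigma^a\nabla_a$ vanishes modulo $z$, so it equals $zN$ for a
$K[z]$-linear endomorphism $N$ of $M$. Since $[\nabla_a,f]=z\partial_af$ and
$[\nabla_a,\nabla_b]=0$, we have
\[
  [N,f]\equiv\beta(f)-\sum_a\sigma^a\partial_af,\qquad
  [N,\nabla_b]=\sum_a(\partial_b\sigma^a)\nabla_a\equiv\sum_a(\partial_b\sigma^a)\Delta_a
  \pmod z.
\]
Let $\bar N\in\End_K(A_\rT)$ be the reduction of $N$. The subring
$A_\rT\subset\End_K(A_\rT)$ is generated by the $f$ and the $\Delta_b$. The formulas above
show that the derivation $[\bar N,-]$ sends these generators into $A_\rT$. So it
restricts to a derivation $D$ of $A_\rT$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:trivial}]
Fix $i$, and let $\xi$ be the cocharacter dual to $\lambda_i$. By
Theorem~\ref{theorem:shift}(1),(2), the reduction of $\bS_\xi$ modulo $z$ is
$A_\rT$-linear. So it is multiplication by some $\sigma\in A_\rT$, which is invertible by
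(3). By (1), Lemma~\ref{lemma:derivation} applies to $\Psi=\bS_\xi$ with
$\beta(f)=-\sigma\,\partial f/\partial\lambda_i$. Dividing the resulting derivation by
$-\sigma$, we get a $K$-derivation $D_i$ of $A_\rT$ with
\[
  D_i(\lambda_i)=1,\qquad D_i(\lambda_j)=0\quad\text{for } j\ne i.
\]

We conclude by Taylor's formula, as in a lemma of Zariski \cite{Za}. The ring $A_\rT$ is
$(\lambda)$-adically complete, so we can define
\[
  \rho_i(b)=\sum_{m\ge0}\frac{(-\lambda_i)^m}{m!}D_i^m(b),\qquad b\in A_\rT.
\]
By the Leibniz rule $\rho_i$ is a $K$-algebra endomorphism. It kills $\lambda_i$, fixes
the other $\lambda_j$, and is the identity modulo $(\lambda)$. Hence
$\rho_1\circ\dots\circ\rho_n$ factors through a $K$-algebra section $A\to A_\rT$ of the
projection $A_\rT\to A$. This section extends to a homomorphism of
$K[[\lambda]]$-algebras $A[[\lambda]]\to A_\rT$. Both sides are $(\lambda)$-adically
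complete with associated graded ring $A[\lambda]$, on which the induced map is the
identity. So the homomorphism is bijective.
\end{proof}

\begin{remark}
The derivations $D_i$ need not kill the coordinates $t_a$. This is why the argument says
nothing about $\QH(X)$, which may be non-reduced.
\end{remark}

\subsection{Isolated fixed points}

\begin{proof}[Proof of Corollary~\ref{corollary:fixed-points}]
By the Bia{\l}ynicki-Birula decomposition $X$ has no odd cohomology. The discriminant of
the trace form of $A_\rT$ over $K[[\lambda,t]]$ is a series in $q$ and $t$ with
coefficients in $S$. Its constant term is the discriminant of $H^*_\rT(X)$ over $S$. This
is non-zero, because by the localisation theorem $H^*_\rT(X)$ becomes a product of fields
over the fraction field of $S$. Thus the generic fibre of the free
$K[[\lambda,t]]$-algebra $A_\rT$ is reduced, and so is $A_\rT$. By
Theorem~\ref{theorem:trivial} the ring $A$ embeds into $A_\rT$, so it is reduced too.
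\end{proof}

\subsection{Homogeneous spaces}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
We use the notation of Section~\ref{subsection:borel} and choose the lifts $\Delta_a$ in
$H^*_\rG(X)$. The evaluation maps are $\rG$-equivariant, so the structure constants have
coefficients in $S^\rW$. Therefore
\[
  A_\rG=\bigoplus_aK[[u,t]]\,\Delta_a
\]
is a subring of $A_\rT$, and $A_\rT=A_\rG\otimes_{S^\rW}S$.

We first check that $A_\rG$ is regular. The small equivariant quantum ring
$H^*_\rG(X)[q]$ is graded, and the Novikov variables have positive degree because $X$ is
Fano. Its quotient by these variables is $\bQ[x_1,\dots,x_n]$. By induction on the degree,
it is generated by $x_1,\dots,x_n$ over $\bQ[q]$. Now let $\gm$ be a maximal ideal of
$A_\rG$. It contains all $u_i$ and $t_a$, so $A_\rG/(\gm^2+(t))$ is a quotient of
$H^*_\rG(X)[q]\otimes_{\bQ[q]}K$. It is thus generated by $n$ elements as a $K$-algebra,
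and
\[
  \dim_K\gm/\gm^2\le n+s+1.
\]
Since $A_\rG$ is finite and free over $K[[u,t]]$, the right-hand side is the dimension of
$(A_\rG)_\gm$. Hence $A_\rG$ is regular. As $S[1/\nu]$ is \'etale over $S^\rW$, the ring
$A_\rT[1/\nu]$ is \'etale over $A_\rG$, and so it is regular as well.

Now identify $A_\rT$ with $A[[\lambda]]$ by Theorem~\ref{theorem:trivial}, and let $\gn$
be a maximal ideal of $A$. The ideal $\gp=\gn[[\lambda]]$ has quotient $K[[\lambda]]$, so
it is prime and does not contain $\nu$. Thus $A[[\lambda]]_\gp$ is regular. The
homomorphism $A_\gn\to A[[\lambda]]_\gp$ is flat and local, and regularity descends along
flat local homomorphisms of noetherian rings \cite[Theorem 23.7]{Ma}. So $A$ is regular,
and therefore generically semisimple.
\end{proof}

\subsection{Deformation directions}

The following complement is needed only for Theorem~\ref{theorem:coadjoint}.

\begin{proposition}\label{proposition:directions}
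Let $X=\rG/\rP$, and let $p$ be a point of $\Spec\QH(X)$ with maximal ideal $\gn$. Let
$\delta_1,\dots,\delta_k$ be basis elements which, together with $1$, span
$\QH(X)/\gn^2$. Then the Zariski tangent space of $\Spec\BQH_\delta(X)$ at $p$ has
dimension $k$.
\end{proposition}

\begin{proof}
By Theorem~\ref{theorem:main} the tangent space $\Theta$ of $\Spec A$ at $p$ has
dimension $s+1$. Consider the linear map
\[
  \pi\colon\Theta\to\QH(X),\qquad v\mapsto\sum_a v(t_a)\Delta_a.
\]
The derivation $\partial_0$ of $A$ shows that $1$ is in its image.

For $\alpha,\gamma\in\gn\subset H^*(X)\otimes K$, define $\partial_\alpha$,
$\nabla_\alpha$, and so on, by linearity. Lemma~\ref{lemma:derivation}, applied to the
trivial torus and to $\Psi=\nabla_\alpha\nabla_\gamma$, gives a derivation of $A$ with
\[
  D(f)=\alpha\,\partial_\gamma f+\gamma\,\partial_\alpha f-\partial_{\alpha\star\gamma}f,
  \qquad f\in K[[t]].
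\]
Since $\alpha$ and $\gamma$ vanish at $p$, the value of $D$ at $p$ is a tangent vector
which $\pi$ sends to $-\alpha\star_0\gamma$. So the image of $\pi$ contains $K+\gn^2$.

By hypothesis, $\pi$ then induces a surjection of $\Theta$ onto the quotient of $\QH(X)$
by the span of the $\delta_i$. Its kernel has dimension $k$, and it is the tangent space
of $\Spec\BQH_\delta(X)$ at $p$.
\end{proof}

\section{Coadjoint varieties}\label{section:coadjoint}

Let $X=\rG/\rP$ be as in Table~\ref{table:coadjoint}. The fundamental weight of $\rP$ is
$\theta$, so in Borel's presentation we may take $x_1=h=\pm\theta$. Thus $h$ is a root.
We order the $u_j$ by degree. Then $\deg u_n$ is the Coxeter number, which equals $r+1$.
The other degrees are listed in Table~\ref{table:degrees}, see \cite[Section 3.7]{Hu}.

\begin{table}[ht]
\centering
\begin{tabular}{ccc}
\hline
Type & Degrees of $x_2,\dots,x_n$ & Degrees of $u_1,\dots,u_{n-1}$\\
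\hline
$\rB_n$ & $2,4,\dots,2n-2$ & $2,4,\dots,2n-2$\\
$\rC_n$ & $2,4,\dots,2n-4$ and $\underline{2}$ & $2,4,\dots,2n-4$ and $\underline{2n-2}$\\
$\rD_n$ & $2,4,\dots,2n-6$ and $\underline{2},\ \underline{n-2}$
        & $2,4,\dots,2n-6$ and $\underline{2n-4},\ \underline{n}$\\
$\rE_6$ & $2,\underline{3},\underline{4},5,6$ & $2,5,6,\underline{8},\underline{9}$\\
$\rE_7$ & $2,\underline{4},\underline{6},6,8,10$ & $2,6,8,10,\underline{12},\underline{14}$\\
$\rE_8$ & $2,\underline{6},8,\underline{10},12,14,18$
        & $2,8,12,14,18,\underline{20},\underline{24}$\\
$\rF_4$ & $2,\underline{4},6$ & $2,6,\underline{8}$\\
$\rG_2$ & $2$ & $2$\\
\hline
\end{tabular}
\smallskip
\caption{Degrees of invariants. The underlined entries remain after cancelling equal
entries of the two columns in pairs.}
\label{table:degrees}
\end{table}

All entries of the table lie between $2$ and $r-1$, and in each row we have
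\begin{equation}\label{eq:socle}
  \sum_{j<n}\deg u_j-\sum_{i>1}\deg x_i<r.
\end{equation}

\subsection{Small quantum cohomology}

By a result of Siebert and Tian (see \cite[Proposition 11]{FP}), a presentation of
$\QH(X)$ is obtained from one of $H^*(X)$ by adding to each relation its quantum
correction. For degree reasons only $u_n$ is corrected, and the correction is
$\kappa qh$ with $\kappa\in\bQ$. If $\kappa$ were zero, then $h$ would be nilpotent in
$\QH(X)$. This is impossible, because the quantum product of two Schubert classes is
non-zero and has non-negative coefficients \cite[Theorem 9.1]{FW}. After rescaling $u_n$
we obtain
\begin{equation}\label{eq:quantum-borel}
  \QH(X)=K[x_1,\dots,x_n]/(u_1,\dots,u_{n-1},\,u_n+qh).
\end{equation}

Let $V=\Spec(S\otimes K)$ be the Cartan subalgebra over $K$. A vector of $V$ is
\textsf{regular} if no root vanishes on it. The next lemma is classical \cite{Ko}.

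\begin{lemma}\label{lemma:coxeter}
Every non-zero vector of $V$ on which $u_1,\dots,u_{n-1}$ vanish is regular.
\end{lemma}

\begin{proof}
A Coxeter element has a regular eigenvector $v_0$ whose eigenvalue $\zeta$ is a primitive
$(r+1)$-st root of unity \cite[Sections 3.17 and 3.19]{Hu}. From
$u_j(v_0)=\zeta^{\deg u_j}u_j(v_0)$ we get $u_j(v_0)=0$ for $j<n$, and hence
$u_n(v_0)\ne0$. So a vector as in the statement has the same invariants as a multiple of
$v_0$. It is therefore $\rW$-conjugate to this multiple.
\end{proof}

\begin{proposition}\label{proposition:small}
Put $J=\bQ[x_1,\dots,x_n]/(h,u_1,\dots,u_{n-1})$. Then $J=H^*(X)/(h)$, and the local ring
of $\Spec\QH(X)$ at the origin $x_1=\dots=x_n=0$ is $J\otimes K$. All other points are
reduced.
\end{proposition}

\begin{proof}
Since $h$ is a root, Lemma~\ref{lemma:coxeter} shows that $h,u_1,\dots,u_{n-1}$ have no
common zero other than $0$. So $J$ is a finite-dimensional graded complete intersection,
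and its top degree is the left-hand side of \eqref{eq:socle}. In particular $u_n$ vanishes
in $J$, which gives $J=H^*(X)/(h)$. Write $u_n\equiv hg$ modulo $u_1,\dots,u_{n-1}$, with
$g$ homogeneous of degree $r$. The last relation in \eqref{eq:quantum-borel} becomes
$h(g+q)$, and $g+q$ is a unit at the origin. So the local ring there is $J\otimes K$.

Let $Z\subset V$ be the subscheme defined by the relations in \eqref{eq:quantum-borel}.
Taking invariants is exact, so $\QH(X)=K[Z]^{\rW_\rP}$. It remains to show that $Z$ is
reduced at any point $v\ne0$. Such a point is regular, so $\nu(v)\neq0$ and the
differentials of the $u_j$ are independent at $v$. Near $v$, the scheme
$u_1=\dots=u_{n-1}=0$ is therefore a smooth curve, and it coincides with the line $Kv$.
On this line the last equation reads
\[
  u_n(cv)+qh(cv)=qh(v)\,(c-c^{r+1}).
\]
As $h(v)\ne0$, it has a simple zero at $c=1$.
\end{proof}

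Next we make the presentation minimal. Whenever one of the relations of degree less than
$r$ contains a variable as a linear term, we use it to eliminate this variable. Each step
removes one variable other than $h$ and one relation of the same degree. We end with
\begin{equation}\label{eq:minimal}
  \QH(X)=K[h,\delta_1,\dots,\delta_k]/(E_1,\dots,E_k,\,E+qh)
\end{equation}
for some $k\geq 0$. Here $E_i$ and $E$ are homogeneous, have rational coefficients and no
linear terms, and $\deg E=r+1$. Setting $q=0$ gives a presentation of $H^*(X)$, so $h$
and the $\delta_i$ form a minimal system of generators of $H^*(X)$.

There is also a minimal system consisting of $h$ and other Schubert classes. The two
systems differ by a graded automorphism of $\bQ[h,\delta]$, and in degrees less than $r$
the quantum and classical products agree. So we may assume that the $\delta_i$ are
Schubert classes.

For the moment, let $d_i$ and $e_i$ denote the degrees of $\delta_i$ and $E_i$. They lie
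between $2$ and $r-1$. Since $J=\bQ[h,\delta]/(h,E_1,\dots,E_k)$ is finite-dimensional,
a pure power of each $\delta_i$ occurs in some $E_j$. Its exponent is at least $2$, and
therefore
\begin{equation}\label{eq:half}
  2d_i<r.
\end{equation}

\subsection{Big quantum cohomology}

\begin{proof}[Proof of Theorem~\ref{theorem:coadjoint}, Parts \textup{(1)} and \textup{(3)}]
The ring $\BQH_\delta(X)$ is free over $K[[t_\delta]]$ and reduces to \eqref{eq:minimal}
modulo $\gt$. By Nakayama's lemma it is the quotient of $K[h,\delta][[t_\delta]]$ by any
relations $\widetilde E_i,\widetilde E$ lifting $E_i$ and $E+qh$. The product is defined
over $\bQ[q]$, and it is homogeneous for $\deg t_{\delta_j}=1-d_j$. Constructing the lifts
order by order in $t_\delta$, we can thus take them homogeneous with coefficients in
$\bQ[q]$.

Modulo $\gt\gm$ the only new terms are multiples of monomials $q^mt_{\delta_j}$. Such a
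term in $\widetilde E$ would require $mr=r+d_j$, which is impossible. In $\widetilde E_i$
it requires $mr=e_i+d_j-1$, which forces $m=1$. Hence
\[
  \widetilde E_i\equiv E_i+q\sum_j\mu_{ij}t_{\delta_j},\qquad
  \widetilde E\equiv E+qh\pmod{\gt\gm},
\]
where $\mu_{ij}\in\bQ$ vanishes unless $e_i+d_j=r+1$.

It follows that the tangent space of $\Spec\BQH_\delta(X)$ at the origin has dimension
$2k-\rk\mu$. On the other hand, $h=-E/q$ lies in the square of the maximal ideal of the
origin in $\QH(X)$. So Proposition~\ref{proposition:directions} applies, and this
dimension is $k$. Thus $\mu$ is invertible.

Multiply the columns $(E_i)$ and $(\widetilde E_i)$ by $\mu^{-1}$. This preserves
homogeneity and the list of degrees, because $\mu$ is block diagonal for the grading. We
arrive at
\[
  \widetilde E_i\equiv E_i+qt_{\delta_i}\pmod{\gt\gm},\qquad e_i=r+1-d_i.
\]

It remains to find $k$ and the $d_i$. The lists $(d_i)$ and $(e_i)$ arose from the two
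columns of Table~\ref{table:degrees} by cancelling pairs of equal entries. By
\eqref{eq:half} we have $d_i<(r+1)/2<e_j$ for all $i$ and $j$, so no further cancellation
is possible. The lists therefore consist of the underlined entries, in agreement with
Table~\ref{table:coadjoint}.
\end{proof}

\subsection{Relation to ADE-singularities}

\begin{proof}[Proof of Theorem~\ref{theorem:coadjoint}, Part \textup{(2)}]
By Proposition~\ref{proposition:small} we only have to identify $J\otimes K$. We know that
$J$ is finite-dimensional, with $k$ generators of degrees $d_i$ and $k$ relations of
degrees $r+1-d_i$.

\smallskip
\noindent\emph{Types $\rB_n$, $\rG_2$, $\rC_n$, $\rF_4$.} Here $k\le1$, so
$J=\bQ[x]/(x^m)$ with $m=1,\ 1,\ n-1,\ 2$ respectively. This is the Jacobian ring of the
$\rA_m$-singularity $x^{m+1}$.

\smallskip
\noindent\emph{Types $\rE_6$, $\rE_8$.} Call the generators $x$ and $y$. There is only one
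monomial in the degree of each relation. The ideals are $(x^3,y^2)$ and $(x^4,y^2)$, which
are the Jacobian ideals of $x^4+y^3$ and $x^5+y^3$.

\smallskip
\noindent\emph{Type $\rE_7$.} The degrees force the ideal to be $(x^2y,\,ax^3+by^2)$, and
$ab\ne0$ because $J$ is finite-dimensional. After rescaling the variables over $K$, this is
the Jacobian ideal of $x^3y+y^3$.

\smallskip
\noindent\emph{Type $\rD_n$.} In the standard coordinates, $S^{\rW_\rP}$ is generated by
$\theta=\varepsilon_1+\varepsilon_2$, $x=\varepsilon_1\varepsilon_2$,
$y=\varepsilon_3\cdots\varepsilon_n$ and the symmetric polynomials in
$\varepsilon_3^2,\dots,\varepsilon_n^2$. In $H^*(X)$ we have
$\prod_{i=1}^n(1-\varepsilon_i^2)=1$, which expresses these symmetric polynomials through
$\theta$ and $x$. So $x$ and $y$ generate $J$, with two relations of degrees $n\le 2n-4$.
The product $xy$ is $\rW$-invariant of degree $n$, so we may take it as the first relation.
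The ideal is then $(xy,\,ax^{n-2}+by^2)$, and again $ab\ne0$. After rescaling the variables
over $K$, this is the Jacobian ideal of $x^{n-1}+xy^2$.
\end{proof}

\end{document}
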